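\documentclass{amsproc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\pa}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\jet}{\mathbf{j}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Aut}{Aut}
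\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{Tr}

\begin{document}

\title[The Weil-Petersson form for large angles]{The Weil-Petersson form on the Teichm\"uller space of hyperbolic surfaces with large conical angles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 53D30, 30F60; Secondary 32G15, 14H10}
\keywords{Hyperbolic surface, conical point, Goldman form, Weil-Petersson volume}

\begin{abstract}
We show that the Weil-Petersson and Goldman forms on the Teichm\"uller space of hyperbolic surfaces with conical points are proportional for all angles, once the Weil-Petersson pairing, which diverges from $2\pi$ on, is replaced by its finite part. We determine the signature of the resulting metric. We then prove that the moduli space always has finite symplectic volume, and we compute this volume in terms of Mirzakhani's polynomials.
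\end{abstract}

\maketitle

\section{Introduction}

Let $(S,x)$ be a compact oriented surface of genus $g$ with $n\geq1$ marked points, such that $\chi:=2g-2+n>0$. Put $N=3g-3+n$ and
\[
\Lambda_-=\{\theta\in\R^n_{\geq0}\mid \theta_1+\dots+\theta_n<2\pi\chi\}.
\]
For $\theta\in\Lambda_-$, every conformal structure $X$ on $S$ carries a unique hyperbolic metric $\la|dz|^2$ with angle $\theta_j=2\pi r_j$ at $x_j$, a zero angle being a cusp (\cite{Hei}, \cite{McO}, \cite{Tro}). The Teichm\"uller space thus acquires two pairings. One is Goldman's form $\omega_G$ \cite{Gol}, pulled back by the holonomy map. The other is the Weil-Petersson pairing $\int_X q\,\ol{q'}/\la$ on the cotangent space $Q=H^0(X,K_X^{\otimes2}(x))$.

Mondello \cite{Mon} proved that the two agree up to a constant if $\theta\in(0,2\pi)^n$. For larger angles he obtained the identity only where the integral converges, which is a proper subspace of $Q$. Below $2\pi$ the pairing is known to define a K\"ahler metric (\cite{TZ} in genus $0$, \cite{ST} in general), whose volume was computed by Anagnostou, Mullane and Norbury (\cite{AN}, \cite{AMN}). Beyond $2\pi$ the divergence has blocked this approach, as explained in the survey \cite[\S2]{CM}, and Sauvaget \cite{Sau} has proposed a substitute for the volume that comes from flat geometry.

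In this paper the restriction on the angles is removed. In the normal coordinate $z$ at $x_j$ (see Section~\ref{sec:var}), write $q=\sum_{k\geq1}q_{j,k}z^{k-2}dz^2$, and let $X_\e$ be the complement of the discs $|z|<\e$. On
\[
Q_\theta:=\{q\in Q\mid q_{j,r_j}=0\text{ whenever }r_j\in\N_+\}
\]
we consider the {\bf finite part} of the Weil-Petersson pairing,
\begin{equation}\label{eq:fp}
h^*_\theta(q,q'):=\lim_{\e\to0}\bigg[\int_{X_\e}\frac{q\,\ol{q'}}{\la}-\sum_{j}\sum_{1\leq k<r_j}\frac{\pi\, q_{j,k}\,\ol{q'_{j,k}}}{4r_j^2(r_j-k)}\,\e^{2(k-r_j)}\bigg].
\end{equation}
Note that $Q_\theta=Q$ unless some angle is a positive multiple of $2\pi$.

\begin{theorem}\label{thm:A}
Let $\theta\in\Lambda_-$, let $m=\sum_j\lfloor r_j\rfloor$ and let $m_0=\#\{j\mid r_j\in\N_+\}$.
\begin{itemize}
\item[(a)] The form $h^*_\theta$ is nondegenerate on $Q_\theta$. Its inverse, regarded as a Hermitian form $h_\theta$ on the tangent space $Q^*$, has $N-m$ positive, $m-m_0$ negative and $m_0$ null directions.
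\item[(b)] The $(1,1)$-form $\omega_\theta:=-2\,\mathrm{Im}\,h_\theta$ is closed, and
\[
\omega_\theta=2\hol^*\omega_G .
\]
\end{itemize}
In particular, if no angle lies in $2\pi\N_+$, then Goldman's form is pseudo-K\"ahler of signature $(N-m,m)$.
\end{theorem}

Thus one direction changes sign each time an angle crosses a multiple of $2\pi$. It also follows that $\omega_\theta^N$ has constant sign, so that the integral
\[
\Vol_{g,n}(\theta):=\int_{\M_{g,n}}\frac{\omega_\theta^N}{N!}
\]
makes sense, for the complex orientation of the orbifold $\M_{g,n}$. We express it through Mirzakhani's polynomials \cite{Mir}
\[
P_{g,n}(L)=\int_{\Mb_{g,n}}\exp\Big(2\pi^2\kappa_1+\tfrac12\sum_j L_j^2\psi_j\Big).
\]

Let $\G$ be a stable graph of type $(g,n)$ with set of edges $E$. Denote by $g_v$ the genus of a vertex $v$ and by $n_v$ its valence, legs included. We call $\phi\in\R_{\geq0}^E$ {\bf feasible} if, for every set $W$ of vertices,
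\begin{equation}\label{eq:cut}
\sum_{j\text{ at }W}\theta_j\ \leq\ 2\pi\sum_{v\in W}(2g_v-2+n_v)+\sum_{e\in\pa W}\phi_e,
\end{equation}
where $\pa W$ consists of the edges with exactly one end in $W$. For $I\subseteq E$, let $\G_I$ be obtained by contracting the edges not in $I$. Set
\[
\mathrm w_\G(\theta,\phi):=\sum_{I\subseteq E\,:\ \phi|_I\text{ is feasible for }\G_I}(-1)^{|I|}.
\]
This function has bounded support in $\phi$.

\begin{theorem}\label{thm:B}
For every $\theta\in\Lambda_-$ the volume is finite, and
\[
\Vol_{g,n}(\theta)=\sum_\G\frac1{|\Aut\G|}\int_{\R_+^E}\mathrm w_\G(\theta,\phi)\prod_vP_{g_v,n_v}(i\theta_v,i\phi_v)\prod_{e\in E}\phi_e\,d\phi_e ,
\]
where $\theta_v,\phi_v$ list the labels of the legs and half-edges at $v$. This is a continuous piecewise polynomial function of $\theta$. It vanishes if some angle lies in $2\pi\N_+$, and otherwise it is nonzero of sign $(-1)^m$.
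\end{theorem}

Sauvaget conjectured that his flat volumes $V_{g,n}$ are the Weil-Petersson ones, and the verification is listed as an open problem in \cite[\S2]{CM}. He constructed and computed $V_{g,n}$ in the range below, and obtained the equality for $\theta_n\leq2\pi$.

\begin{corollary}\label{cor:C}
If $\theta\in\Lambda_-$ satisfies $\theta_1,\dots,\theta_{n-1}<\pi$ and $\theta_n\leq4\pi$, then $\Vol_{g,n}(\theta)=(4\pi^2)^NV_{g,n}(r)$.
\end{corollary}

We do not prove that Sauvaget's limit exists outside this range, nor his finer conjecture about currents.

Several of the techniques have a precedent. The computation of Goldman's form in Section~\ref{sec:hol} is of the kind used by Kawai \cite{Kaw}. The integration by parts that detects the negative directions is modelled on Samols' formula for vortices \cite{Sam}. The fiber integral and the potential of Section~\ref{sec:pot} extend those of \cite{Wol}, \cite{ST} and \cite{TZ}. That a conical function on the boundary strata can govern a Chern-Weil integral is a lesson of \cite{BKK} and \cite{BBHJ}, and integrals over Newton regions appear in Aluffi's work on Segre classes \cite{Alu}. Graph sums of a similar shape occur in string theory \cite{CEMR}.

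\section{Admissible metrics and their variations}\label{sec:var}

Write $\dot X=X\setminus x$. Densities are integrated against the Lebesgue measure of a local coordinate. A metric $\la|dz|^2$ has curvature $-1$ if and only if $(\log\la)_{z\bar z}=\la/2$.

\begin{definition}
Such a metric on $\dot X$ is {\bf $\theta$-admissible} if each $x_j$ has a {\bf normal coordinate} $z$, that is, one in which the metric reads
\[
\frac{|d\zeta|^2}{\sigma(s)^2},\qquad \zeta=\log z=-s+i\alpha,\qquad \sigma(s)=\frac{\sinh(r_js)}{r_j}\quad(\sigma(s)=s\text{ if }r_j=0).
\]
\end{definition}

The normal coordinate is unique up to rotation. It exists as soon as the ratio between the metric and this model is bounded above and below near $x_j$ (see \cite{FSX}). By \cite{Hei}, $X$ has exactly one $\theta$-admissible metric for each $\theta\in\Lambda_-$.

For a $(1,0)$ vector field $V$, a Beltrami differential $\mu$ and a function $f$, put
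\[
\dv V=\la^{-1}(\la V)_z,\qquad \beta(\mu)=\la^{-1}(\la\mu)_z,\qquad \nabla^2f=\la(\la^{-1}f_z)_z .
\]
The curvature equation gives
\begin{equation}\label{eq:div}
(\dv V)_{\bar z}=\beta(V_{\bar z})+\tfrac\la2V,\qquad (\dv V)_{z\bar z}-\tfrac\la2\dv V=\beta(V_{\bar z})_z .
\end{equation}
Near $x_j$ we always compute in the coordinate $\zeta$, and we write $r=r_j$ and $c=\sigma'/\sigma$. Then $c_\zeta=\la/2$, $\la_\zeta=c\la$ and $c^2-\la=r^2$. So the functions $J_k:=\dv(z^k\pa_\zeta)=(k+c)z^k$, for integer $k$, satisfy
\begin{equation}\label{eq:J}
\begin{aligned}
(J_k)_{\bar\zeta}&=\tfrac\la2z^k,&\qquad (\ol{J_k})_{\bar\zeta}&=\big(k(k+c)+\tfrac\la2\big)\bar z^k,\\
\nabla^2J_k&=k(k^2-r^2)z^k,& \nabla^2\ol{J_k}&=0 .
\end{aligned}
\end{equation}

From now on, {\it Beltrami differentials are smooth with compact support in $\dot X$}. They represent all tangent vectors to Teichm\"uller space, through the pairing $\langle q,\mu\rangle=\int q\mu$.

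\begin{lemma}\label{lem:var}
{\rm(a)} Let $\mu_t$ depend linearly on finitely many complex parameters $t$. For small $t$, the admissible metric of the deformed surface is $e^{u_t}\la|dz+\mu_td\bar z|^2$, where $u$ is smooth in $(t,z)$ and $t\mapsto u_t$ is a smooth map to the space of bounded functions.

{\rm(b)} For $\mu_t=t\mu$, the function $U=\pa_tu_t|_{t=0}$ satisfies
\begin{equation}\label{eq:U}
U_{z\bar z}-\tfrac\la2U=\beta(\mu)_z,
\end{equation}
and near each $x_j$ it has a convergent expansion $U=\sum_{k\geq0}A_kJ_k+\sum_{k\geq1}B_k\ol{J_k}$.
\end{lemma}

\begin{proof}
(a) Let $\Delta_t$ and $K_t$ be the Laplacian and the curvature of $\la|dz+\mu_td\bar z|^2$. We must solve $\Delta_tu=2K_t+2e^u$. Take uniform H\"older spaces with respect to a conformal metric equal to $|d\zeta|^2$ near $x$, and let $\mathcal B=\{u\in C^{2,1/2}\mid\Delta_0u\in C^{0,1/2}\}$ with the graph norm. As $\Delta_t-\Delta_0$ and $K_t+1$ are supported in a fixed compact set, the equation is a smooth one from $\mathcal B$ to $C^{0,1/2}$, with linearization $\Delta_0-2$.

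This operator is injective. Indeed, if $u$ is a real element of the kernel, then $\max(\pm u,0)$ is bounded and subharmonic, so it extends to $X$ and is constant; hence $u=0$. It is also surjective. The Dirichlet problems for $(\Delta_0-2)u=f$ on an exhaustion have solutions bounded by $\sup|f|/2$. Since $\la$ and its derivatives are bounded on the ends, Schauder estimates give a limit in $\mathcal B$. Now apply the implicit function theorem and interior regularity. The new metric is admissible because $u_t$ is bounded.

(b) Choose local holomorphic coordinates $w(t,z)$ on the deformed surfaces, holomorphic in $t$, with $w(0,z)=z$. Then $v=\pa_tw|_{t=0}$ satisfies $v_{\bar z}=\mu$. Write the metric as $\tilde\la(t,w)|dw|^2$, so that
\begin{equation}\label{eq:tilde}
u_t+\log\la=\log\tilde\la(t,w(t,z))+\log|w_z|^2,\qquad \pa_t\log\tilde\la\big|_{t=0}=U-\dv v .
\end{equation}
The last function solves the linearized curvature equation $f_{z\bar z}=\la f/2$. So \eqref{eq:U} follows from \eqref{eq:div}.

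Near $x_j$, the $k$-th Fourier coefficient of $U$ in $\alpha$ is a bounded solution of $f''=(k^2+2\la)f$. By convexity this equation has unbounded solutions, so the bounded ones are the multiples of $(|k|+c)e^{-|k|s}$. The bound on $U$ along one circle gives the convergence.
\end{proof}

By \eqref{eq:J}, the first derivatives of $U$ are $O(s^{-2})$ at the ends. Hence products of $U$ with such derivatives leave no boundary terms.

\section{The Weil-Petersson pairing}\label{sec:wp}

Near $x_j$ we have $q=\sum q_{j,k}z^kd\zeta^2$, and the integral in \eqref{eq:fp} is locally equal to $2\pi\sum_kq_{j,k}\ol{q'_{j,k}}\int^{-\log\e}e^{-2ks}\sigma^2ds$. For $r>0$ we have $4r^2\sigma^2=e^{2rs}-2+e^{-2rs}$, so the limit \eqref{eq:fp} exists on $Q_\theta$. It is characterized as follows: the integral over $X_\e$ equals $h^*_\theta(q,q')+o(1)$ plus a combination of negative powers of $\e$.

Given $\mu$, let $U$ be as in Lemma~\ref{lem:var} and put $\beta=\beta(\mu)$. Define a $(0,1)$-form $\gamma$, a vector field $Y$ and a quadratic differential $q^\mu$ by
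\[
\gamma=\beta-U_{\bar z},\qquad Y=2\gamma/\la,\qquad \ol{q^\mu}=\la(\mu+Y_{\bar z}).
\]
Equation \eqref{eq:U} says that $\gamma_z=-\la U/2$.

\begin{lemma}\label{lem:dual}
The differential $q^\mu$ belongs to $Q_\theta$, with $q^\mu_{j,k}=2k(r_j^2-k^2)\ol{B_k}$. Moreover, $h^*_\theta(q,q^\mu)=\langle q,\mu\rangle$ for all $q\in Q_\theta$.
\end{lemma}

\begin{proof}
We have $\la Y_{\bar z}=2(\gamma_{\bar z}-(\log\la)_{\bar z}\gamma)$. Therefore
\[
(\la Y_{\bar z})_z=-\la U_{\bar z}-\la\gamma=-\la\beta=-(\la\mu)_z ,
\]
and $q^\mu$ is holomorphic on $\dot X$. Near $x_j$ it equals $-2\nabla^2\ol U$, so \eqref{eq:J} gives its coefficients and shows that it lies in $Q_\theta$.

Again by \eqref{eq:J}, near $x_j$ we have
\[
Y=-\sum_k A_kz^k-\sum_k B_k\big(1+2k(k+c)\sigma^2\big)\bar z^k.
\]
Stokes' theorem yields, with $s=-\log\e$,
\[
\int_{X_\e}\frac{q\,\ol{q^\mu}}{\la}=\langle q,\mu\rangle+\pi\sum_j\sum_{k\geq1}q_{j,k}B_k\,\e^{2k}\big(1+2k(k+c)\sigma^2\big).
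\]
For $r>0$, the function $(k+c)\sigma^2$ is a combination of $\e^{-2r}$, $1$ and $\e^{2r}$. For $r=0$ it is a polynomial in $\log\e$. A constant term could thus arise only from $k=r_j$, and in that case $q_{j,k}=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(a)]
A nonzero $q\in Q_\theta$ pairs nontrivially with some $\mu$. By Lemma~\ref{lem:dual}, $h^*_\theta$ is therefore nondegenerate, every element of $Q_\theta$ is some $q^\mu$, and the inverse form is
\[
h_\theta(\mu,\mu')=\langle q^{\mu'},\mu\rangle=h^*_\theta(q^{\mu'},q^\mu).
\]
Its radical is the annihilator of $Q_\theta$.

Since $m<\chi$, the bundle $K_X^{\otimes2}(x-\sum\lfloor r_j\rfloor x_j)$ has degree greater than $2g-2$. By Riemann-Roch, the $m$ functionals $q_{j,k}$ with $1\leq k\leq r_j$ are independent. So the radical has dimension $m_0$. On the common kernel of these functionals, which has dimension $N-m$, the integral converges and $h_\theta^*$ is positive definite. It remains to find $m-m_0$ negative directions.

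Let $V$ be a smooth vector field on $\dot X$ that equals $\sum_{1\leq k<r_j}a_{j,k}z^{-k}\pa_\zeta$ near each $x_j$, and let $\mu=V_{\bar z}$. By Stokes' theorem, $\langle q,\mu\rangle=-\pi\sum a_{j,k}q_{j,k}$. Hence
\[
h_\theta(\mu,\mu)=-2\pi\sum_{j,k}k(r_j^2-k^2)\,a_{j,k}\ol{B_k}.
\]
By \eqref{eq:div}, the function $Z=U-\dv V$ solves $Z_{z\bar z}=\la Z/2$ on the whole of $\dot X$. So
\[
\int_{X_\e}\big(\la|Z|^2+2|Z_{\bar z}|^2\big)=-\sum_j\int_{|z|=\e}\ol Z\,Z_{\bar\zeta}\,d\alpha .
\]
On the right, only the modes $e^{-ik\alpha}$ with $1\leq k<r$ can survive as $\e\to0$. The coefficients of such a mode in $Z$ and in $Z_{\bar\zeta}$ are
\[
-a_{j,k}e^{ks}(c-k)+B_ke^{-ks}(c+k),\qquad -a_{j,k}e^{ks}\tfrac\la2+B_ke^{-ks}\big(k(k+c)+\tfrac\la2\big).
\]
As $c\to r$ and $e^{2ks}\la\to0$, the right-hand side tends to $2\pi\sum k(r_j^2-k^2)\ol{a_{j,k}}B_k$. We conclude that
\[
h_\theta(\mu,\mu)=-\int\big(\la|Z|^2+2|Z_{\bar z}|^2\big).
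\]
This is negative unless $Z=0$, which forces all the $m-m_0$ coefficients $a_{j,k}$ to vanish.
\end{proof}

We will also use an expression for $h_\theta$ that involves no regularization.

\begin{lemma}\label{lem:energy}
We have $h_\theta(\mu,\mu)=\int(\la|\mu|^2-\la|U|^2-2|\gamma|^2)$. Moreover,
\[
|h_\theta(\mu,\mu)|\leq\int\big(\la|\mu|^2+2|\beta(\mu)|^2\big).
\]
\end{lemma}

\begin{proof}
Integrating by parts, $h_\theta(\mu,\mu)=\int\bar\mu\,\ol{q^\mu}=\int\la|\mu|^2-2\int\bar\beta\gamma$. Multiplying $\gamma_z=-\la U/2$ by $\ol U$ and integrating, we get $2\int\bar\beta\gamma=\int(\la|U|^2+2|\gamma|^2)$. By Cauchy-Schwarz, $\|\gamma\|_2\leq\|\beta\|_2$, so the last quantity is at most $2\int|\beta|^2$.
\end{proof}

\section{Holonomy and Poisson structures}\label{sec:hol}

Let $\xi$ be the flat $\mathfrak{sl}_2(\R)$-bundle on $\dot X$ associated to the holonomy. By Lemma~\ref{lem:var} the holonomy varies smoothly, so $\mu$ determines a class $d\hol(\mu)\in H^1(\dot X;\xi)$. A class is {\bf parabolic} if it has a compactly supported representative. On parabolic classes, {\bf Goldman's form} is $\omega_G([a],[a'])=\int\tr(a\wedge a')$, where one of the two representatives has compact support. This definition makes sense for all angles.

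\begin{proposition}\label{prop:gold}
The class $d\hol(\mu)$ is parabolic, and $\hol^*\omega_G=-\mathrm{Im}\,h_\theta$.
\end{proposition}

\begin{proof}
View $\mathfrak{sl}_2(\C)$ as the space of vector fields $(a_0+a_1T+a_2T^2)\pa_T$. The trace form is then $\frac12a_1a_1'-a_0a_2'-a_2a_0'$. Let $w$ be a branch of the developing map. To a smooth vector field $V$ we attach the section
\[
\jet V=V+V_w(T-w)+\tfrac12V_{ww}(T-w)^2
\]
of $\xi\otimes\C$, which does not depend on the branch. It satisfies
\begin{equation}\label{eq:jet}
d\jet V=\tfrac12V_{www}(T-w)^2dw+\big(V_{\bar w}+O(T-w)\big)d\bar w .
\end{equation}
Also $V_{www}=\nabla^2\dv V$, because $(\log\la)_{ww}=\frac12(\log\la)_w^2$.

Let now $V$ be the derivative of the developing map along $t\mu$, for real $t$. It is a vector field on the universal cover, and deck transformations change it by the Killing fields that form the cocycle $d\hol(\mu)$. So $d\jet V$ descends to $\dot X$ and represents this class, up to a universal sign. Differentiating the pulled-back metric gives $V_{\bar z}=\mu$ and $\dv V+\ol{\dv V}=U+\ol U$. By \eqref{eq:div}, $(U-\dv V)_{\bar z}=-\frac\la2(Y+V)$. Hence
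\[
V_{www}=\nabla^2U+\nabla^2\big(\ol{U-\dv V}\big)=\nabla^2U-\tfrac12q^\mu .
\]
Near $x_j$, this equals $v_{www}$ for the holomorphic field $v=\sum_{k\geq1}(A_k+\ol{B_k})z^k\pa_\zeta$, by \eqref{eq:J}. Thus $d\jet V=d\jet v$ is exact there, and the class is parabolic.

Take two differentials $\mu,\mu'$, and make $d\jet V'$ compactly supported by subtracting the differentials of cut-offs of the sections $\jet v'$. By Stokes' theorem, this changes $\int\tr(d\jet V\wedge d\jet V')$ by multiples of the residues of $v_{www}v'dw$ at $x$. They vanish, since $v_{www}dw^2$ has at most a simple pole and $v'$ has a zero at $x_j$. So \eqref{eq:jet} gives
\[
\hol^*\omega_G(\mu,\mu')=i\int\big(V_{www}\,\mu'-V'_{www}\,\mu\big).
\]
Finally, $\int\mu'\,\nabla^2U=\int\beta(\mu')_zU=\int(U'_{z\bar z}-\frac\la2U')U$ is symmetric in $\mu$ and $\mu'$, by Green's formula. What remains is $\frac i2(h_\theta(\mu,\mu')-h_\theta(\mu',\mu))=-\mathrm{Im}\,h_\theta(\mu,\mu')$.
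\end{proof}

This proves Theorem~\ref{thm:A}(b), except for the closedness, which is contained in Proposition~\ref{prop:pot} below.

\begin{remark}
Suppose that no angle lies in $2\pi\N_+$. Identify $q$ with the real covector $\mathrm{Re}\langle q,\cdot\rangle$, and $\mu$ with $\hol^*\omega_G(\cdot,\mu)$. Then the Poisson structure $\eta$ dual to Goldman's form is $\eta(q,q')=\mathrm{Im}\,h_\theta^*(q,q')$ on the whole cotangent space. The constant differs from that of \cite{Mon} because we normalize $\omega_\theta$ as in \cite{Mir}.
\end{remark}

\section{A potential}\label{sec:pot}

Let $\pi$ be the universal curve over $\Mb_{g,n}$ and let $dd^c=\frac i{2\pi}\pa\bar\pa$. On the universal punctured smooth curve, the admissible metrics have curvature form $\Theta=dd^c\log\la$. Its restriction to a fiber is the area form divided by $2\pi$.

\begin{lemma}\label{lem:fiber}
The fiber integral of $\Theta^2$ converges absolutely and equals $\omega_\theta/2\pi^2$.
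\end{lemma}

\begin{proof}
It suffices to restrict to a disc $t\mapsto t\mu$ and to compute at $t=0$. By \eqref{eq:tilde} and \eqref{eq:div}, the matrix of $\pa\bar\pa\log\tilde\la$ in the frame $(\pa_t+v\pa_w,\pa_w)$ has diagonal entries $u_{t\bar t}$ and $\la/2$. Its off-diagonal entry is $(U-\dv v)_{\bar z}+\la v/2=-\gamma$. So the fiber integral is
\[
\frac1{2\pi^2}\Big(\int\la u_{t\bar t}-2|\gamma|^2\Big)\,i\,dt\wedge d\bar t ,
\]
and it converges absolutely. The area $\int e^{u_t}\la(1-|t\mu|^2)$ is constant, so that $\int\la u_{t\bar t}=\int\la(|\mu|^2-|U|^2)$. Now apply Lemma~\ref{lem:energy}.
\end{proof}

Fix smooth Hermitian metrics on the bundles $K_\pi(x)$ and $\mathcal O(x_j)$ over the compact universal curve, where $K_\pi$ is the relative dualizing sheaf. The first induces on each $\dot X$ a conformal metric $\hat\la$ with cylindrical ends. Put
\[
\la_0=\hat\la\prod_j\|1_{x_j}\|^{2r_j},\qquad\Theta_0=dd^c\log\la_0,\qquad f=\log\frac{\la}{\la_0},\qquad F(X)=\int_Xf(\Theta+\Theta_0).
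\]
The form $\Theta_0$ extends smoothly to the compact universal curve, where it represents $c_1(K_\pi(x))-\sum r_j[x_j]$. The function $F$ is smooth on $\M_{g,n}$ by Lemma~\ref{lem:var}.

\begin{proposition}\label{prop:pot}
There are a smooth closed $(1,1)$-form $\Omega$ on $\Mb_{g,n}$, of class $\kappa_1-\sum r_j^2\psi_j$, and a bounded smooth function $F_0$ on $\M_{g,n}$ such that
\[
\omega_\theta/2\pi^2=\Omega+dd^c(F+F_0).
\]
\end{proposition}

\begin{proof}
The Deligne pairing of two smooth Hermitian line bundles on the universal curve is a line bundle on $\Mb_{g,n}$. It carries a metric whose curvature over $\M_{g,n}$ is the fiber integral of the product of the curvatures \cite{Del}, and this metric is continuous on $\Mb_{g,n}$ \cite{Mor}. By bilinearity, $\pi_*\Theta_0^2=\Omega+dd^cF_0$ with $F_0$ bounded and $[\Omega]=\pi_*[\Theta_0]^2=\kappa_1-\sum r_j^2\psi_j$.

It remains to check that $\pi_*(\Theta^2-\Theta_0^2)=dd^cF$ on each disc $t\mapsto t\mu$. Near $x_j$ this family is a product with coordinates $(t,\zeta)$, and $f=O(\log s)$. The $t\bar t$-coefficient of $\Theta+\Theta_0$ is bounded. Its mixed coefficients are bounded in $L^2(ds\,d\alpha)$, locally uniformly in $t$. This follows from Caccioppoli's inequality, since $\pa_tu$ is a bounded solution of $(\pa_tu)_{\zeta\bar\zeta}=\frac12e^u\la\,\pa_tu$ and $\la$ is integrable.

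Fix a smooth nonincreasing function $\rho$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Multiply the identity $\Theta^2-\Theta_0^2=dd^cf\wedge(\Theta+\Theta_0)$ by a test function of $t$ and, near $x$, by $\rho(s/R)$. Then integrate by parts twice. The terms with two derivatives on $\rho$ are $O(R^{-1}\log R)$. Those with one derivative on $\rho$ are $O(R^{-1/2}\log R)$, by Cauchy-Schwarz. Letting $R\to\infty$ proves the claim.
\end{proof}

\section{Degenerating surfaces}\label{sec:deg}

Cover $\Mb_{g,n}$ by finitely many relatively compact plumbing charts, and consider one centered at a curve with dual graph $\G$. It has a small coordinate $t_e$ for each edge, and further coordinates $t'_i$. A smooth fiber $X$ is the union of thick parts $X_v$, which contain the marked points and vary in a compact family, and of necks $\{zz'=t_e,\ |z|,|z'|\leq1\}$. Put
\[
\ell_e=-\log|t_e|^2,\qquad L=3+\sum_e\ell_e,\qquad D_v=2g_v-2+n_v-\sum_{j\text{ at }v}r_j .
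\]
In this section, constants do not depend on the point of the chart.

In the coordinate $\log z=-s+i\alpha$, a neck is the cylinder $0\leq s\leq\ell_e/2$. On it, $\log\hat\la$ and $\log\la_0$ are restrictions of smooth functions of $z$, $z'$ and the other parameters. So the metrics $\hat\la$ have uniformly bounded geometry, and the Schwarz lemma gives $\la\leq C\hat\la$. The density of $\Theta_0|_X$ with respect to $\hat\la$ is bounded, and it decays exponentially along the necks and the ends.

\begin{lemma}\label{lem:grad}
On $\dot X$ we have $f\leq C$ and $|df|_{\hat\la}\leq C$.
\end{lemma}

\begin{proof}
Outside fixed discs around $x$, the first bound follows from $\la\leq C\hat\la$. Inside them $f+C|z|^2$ is subharmonic and bounded above, so the maximum principle applies.

For $p\neq p'\in X$, let $G$ solve $dd^cG=\delta_p-\delta_{p'}$. Each regular level set of $G$ carries unit flux, so $\int_{a<G<b}|\nabla G|^2=4\pi(b-a)$. On a conformal unit disc that avoids $p$ and $p'$, write $G=\mathrm{Re}\,H$ with $H$ holomorphic. If the image of $H$ contains a disc of radius $R$, then $\pi R^2\leq4\pi\cdot2R$. By Bloch's theorem, $|H'(0)|$ is therefore bounded by a universal constant. Thus
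\[
|dG|_{\hat\la}\leq C\big(1+\mathrm{dist}(\cdot,p)^{-1}+\mathrm{dist}(\cdot,p')^{-1}\big).
\]
Now $dd^cf=\Theta-\Theta_0$ as currents on $X$, and both measures have mass $\chi-\sum r_j>0$. So $df$ is the integral of $dG$ against $\Theta(p)\Theta_0(p')$, divided by this mass. Both measures have bounded density and bounded total variation, and the second bound follows.
\end{proof}

\begin{lemma}\label{lem:C2}
We have $\pm\omega_\theta\leq C\varpi$, where
\[
\varpi=\sum_e\frac{i\,dt_e\wedge d\bar t_e}{\ell_e|t_e|^2}+\sum_i i\,dt_i'\wedge d\bar t_i' .
\]
\end{lemma}

\begin{proof}
The vector $t_e\pa/\pa t_e$ is represented by $\mu=\pm\bar\pa(a(s)\,z\pa_z)$, where $a$ goes from $0$ to $1$ across the neck. We can choose $a$ so that $\mu$ and its first derivatives are $O(1/\ell_e)$. The vectors $\pa/\pa t'_i$ are represented by differentials bounded in $C^1$ and supported in the thick parts, away from $x$. On all these supports $d\log\la$ is bounded, by Lemma~\ref{lem:grad}. Hence $\int(\la|\mu|^2+2|\beta(\mu)|^2)$ is $O(1/\ell_e)$ in the first case and $O(1)$ in the second. Apply Lemma~\ref{lem:energy} and the triangle inequality.
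\end{proof}

The growth of $F$ is described by a minimum problem on $\G$.

\begin{definition}
A {\bf flow} assigns a real number $b_{\vec e}$ to each oriented edge, and changes sign with the orientation. It is {\bf feasible} if $\sum_{\vec e\text{ from }v}b_{\vec e}\leq D_v$ for every vertex $v$. For $\ell\in\R^E_{\geq0}$, we let
\[
\Phi_\G(\ell)=\min\Big\{\sum_e\ell_eb_e^2\ \Big|\ b\text{ is a feasible flow}\Big\}.
\]
\end{definition}

The minimum is attained at a flow with all $|b_e|\leq\chi$ (Lemma~\ref{lem:flow}).

\begin{proposition}\label{prop:C0}
We have $F=\Phi_\G(\ell)+O(\log L)$.
\end{proposition}

\begin{proof}
Let $\mathcal E=\int_Xdf\wedge d^cf=\frac1{4\pi}\int|\nabla f|^2$. Since $\int f(\Theta_0-\Theta)=\mathcal E$, we have
\begin{equation}\label{eq:two}
F=\mathcal E+2\int f\Theta=2\int f\Theta_0-\mathcal E .
\end{equation}
We estimate the three quantities on the right. Let $f_v$ be the value of $f$ at a point of $X_v$ outside the discs around $x$.

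First, $\int f\Theta=O(\log L)$. Indeed, the set where $f\geq-\log L$ contributes $O(\log L)$, since $f\leq C$ and $\Theta$ has fixed mass. Elsewhere $|f|e^f\leq(\log L)/L$, and the complement of the discs around the cusps has $\la_0$-area $O(L)$. On those discs the Schwarz lemma gives $e^f\leq C(1+s)^{-2}$, so $|f|e^f\leq Ce^{3f/4}$ has bounded integral.

Next, orient a neck from $v$ to $v'$, and let $b_{\vec e}(s)$ be the mean of $-\frac12\pa_s\log\la$ on the circle at $s$. Cut each neck along one such circle. By Gauss-Bonnet, the piece containing $X_v$ has area
\begin{equation}\label{eq:GB}
2\pi\Big(D_v-\sum_{\vec e\text{ from }v}b_{\vec e}(s_e)\Big)>0 .
\end{equation}
Averaging over the positions $s_e$ of the cuts gives a feasible flow $b$. By Lemma~\ref{lem:grad} it is bounded, and $f_v-f_{v'}=\ell_eb_{\vec e}+O(1)$. Cauchy-Schwarz on the necks then yields
\begin{equation}\label{eq:E}
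\mathcal E\geq\sum_e\ell_eb_e^2-O(1).
\end{equation}
Together with \eqref{eq:two}, this proves that $F\geq\Phi_\G(\ell)-O(\log L)$.

Finally, cut the necks in the middle and apply Gauss-Bonnet to $\la_0$. The mass of $\Theta_0$ on the piece containing $X_v$ is $D_v-\sum_{\vec e\text{ from }v}b^0_{\vec e}$, for a flow with $b^0_e=O(e^{-\ell_e/4})$. On that piece $\int|f-f_v||\Theta_0|=O(1)$, by Lemma~\ref{lem:grad} and the decay of $\Theta_0$. As $b^0_{\vec e}(f_v-f_{v'})=O(1)$, we obtain
\[
\int f\Theta_0=\sum_vD_vf_v+O(1).
\]
Let $b^*$ be a minimizing flow with $|b^*_e|\leq\chi$. The numbers $D_v-\sum_{\vec e\text{ from }v}b^*_{\vec e}$ are nonnegative and bounded, and $f_v\leq C$. Hence $\sum D_vf_v\leq\sum\ell_eb_eb_e^*+O(1)$. By \eqref{eq:two} and \eqref{eq:E},
\[
F\leq\sum_e\ell_e(2b_eb_e^*-b_e^2)+O(1)\leq\sum_e\ell_e(b_e^*)^2+O(1)=\Phi_\G(\ell)+O(1).\qedhere
\]
\end{proof}

\section{An explicit formula}\label{sec:formula}

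Let $\iota_\G:\Mb_\G=\prod_v\Mb_{g_v,n_v}\to\Mb_{g,n}$ be the gluing map. Denote by $\delta$ and $\delta_\G$ the total boundary divisors of $\Mb_{g,n}$ and $\Mb_\G$. Let $\nu_e=-\psi_e-\psi'_e$ be the class of the normal line at the node $e$. Recall that $\iota_\G^*\delta=\delta_\G+\sum\nu_e$, and that $\kappa_1$ restricts to the sum of the classes $\kappa_1$ of the factors. The excess intersection formula \cite[Appendix A]{GP} gives, for real constants $c_B$ attached to the boundary divisors $B$,
\begin{equation}\label{eq:exp}
\exp\Big(\sum_Bc_BB\Big)=\sum_\G\frac1{|\Aut\G|}\,\iota_{\G*}\prod_{e\in E}\int_0^{c_e}e^{y\nu_e}dy ,
\end{equation}
where $c_e$ is the constant of the divisor defined by the node $e$.

Let $\Nn_\G$ be the set of $y\in\R^E$ such that some feasible flow satisfies $b_e^2\leq y_e$ for all $e$. Fix $M\geq\chi^2$, write $\kappa(r)=\kappa_1-\sum r_j^2\psi_j$, and define the cohomology class
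\begin{equation}\label{eq:S}
\Ss_{g,n}(r)=\sum_\G\frac{(-1)^{|E|}}{|\Aut\G|}\,\iota_{\G*}\int_{\Nn_\G\cap[0,M]^E}\exp\Big(\kappa(r)+M\delta_\G+\sum_ey_e\nu_e\Big)dy .
\end{equation}

\begin{proposition}\label{prop:vol}
The volume is finite, and $\Vol_{g,n}(\theta)=(2\pi^2)^N\int_{\Mb_{g,n}}\Ss_{g,n}(r)$.
\end{proposition}

\begin{proof}
We first make the functions $\ell_e$ independent of the chart. The normalization $\tilde\delta\to\Mb_{g,n}$ of the boundary is an immersion. Extend it to a local diffeomorphism of a tubular neighborhood, pull back the complex structure, and choose a smooth Hermitian metric on $\mathcal O(\tilde\delta)$. Near the branch $t_e=0$, the function $-\log\|1\|^2$ differs from $-\log|t_e|^2$ by a smooth function, and from now on we call it $\ell_e$. The estimates of Section~\ref{sec:deg} are unaffected. The form $dd^c\ell_e$ extends smoothly across the branch, where it represents $\nu_e$.

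Let $\Psi_\G(\ell)=\Phi_\G(\ell)-M\sum\ell_e$. Adding $M\log\|1_\delta\|^2$ to the potential, for a smooth metric on $\mathcal O(\delta)$, we can rewrite Propositions~\ref{prop:pot} and \ref{prop:C0} as
\[
\omega_\theta/2\pi^2=\Omega'+dd^cF',\qquad[\Omega']=\kappa(r)+M\delta,\qquad F'=\Psi_\G(\ell)+O(\log L),
\]
with $\Omega'$ smooth on $\Mb_{g,n}$. For large $R$, let $\rho_R=\prod_e\rho(\ell_e/R)$, and let $\Psi_R$ be the smoothing of $\Psi_\G$ given by Lemma~\ref{lem:smooth}. Neither function depends on $\ell_e$ where $\ell_e<\sqrt R-1$, and both are compatible with contraction of edges. So they are globally defined on $\M_{g,n}$. Put $\Omega_R=\Omega'+dd^c\Psi_R$.

\smallskip
{\it Step 1: replacing $F'$ by $\Psi_R$.} As $\rho_R$ has compact support,
\[
\int\rho_R\big((\Omega'+dd^cF')^N-\Omega_R^N\big)=\int(F'-\Psi_R)\,dd^c\rho_R\wedge\sum_{k=0}^{N-1}(\Omega'+dd^cF')^k\wedge\Omega_R^{N-1-k}.
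\]
On the support of $\rho_R$ we have $F'-\Psi_R=O(\sqrt R)$. Since $d\ell_e\wedge d^c\ell_e\leq C\ell_e\varpi$, we also have $\pm dd^c\rho_R\leq C\varpi/R$ and, by Lemma~\ref{lem:smooth}(c), $\pm\Omega_R\leq C\varpi$. The integral of $\varpi^N$ over the support is $O(\log^NR)$. By Lemma~\ref{lem:C2}, the difference above is therefore $O(R^{-1/2}\log^NR)$.

\smallskip
{\it Step 2: localizing on the strata.} Let $y_e=\pa\Psi_R/\pa\ell_e$. Then
\[
\exp\Omega_R=\sum_{I\subseteq E}\exp\Big(\Omega'+\sum_ey_e\,dd^c\ell_e\Big)\wedge\prod_{e\in I}dy_e\wedge d^c\ell_e .
\]
Call an edge {\it long} at a point if $\ell_e\geq\sqrt R-1$ there. For the other edges $y_e=0$, so the $I$-th term is supported where all the edges in $I$ are long.

For each long edge, use $\ell_e$ and $\alpha_e=\arg t_e$ as coordinates. Then $d^c\ell_e=-d\alpha_e/2\pi$ plus a form that is smooth on the whole chart. The components of such a smooth form along $d\ell_e$ and $d\alpha_e$ are $O(|t_e|)=O(e^{-\sqrt R/2})$. All other coefficients are bounded, and the support of $\rho_R$ has coordinate volume $O(R^N)$. So we may discard every monomial in which $d\ell_e$ or $d\alpha_e$, for a long edge $e$, is supplied by a smooth form.

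This removes from the $I$-th term the region where an edge outside $I$ is long. On the remaining region, $\rho_R$ and $\Psi_R$ are the functions attached to $\G_I$. With the same negligible error, the smooth forms and a partition of unity may be replaced by their restrictions to the stratum $\{t_e=0\mid e\in I\}$, and the integral along the stratum may be extended to all of it. Moreover,
\[
\prod_{e\in I}dy_e\wedge d^c\ell_e=\det\Hess\Psi_R\,\prod_{e\in I}d\ell_e\wedge d^c\ell_e ,
\]
and $d\ell_e\wedge(-d\alpha_e)$ is positively oriented. Stable curves with a chosen set of nodes are parametrized by $\coprod_\G\Mb_\G/\Aut\G$. Integrating over the angles and the strata, we obtain
\[
\int\rho_R\exp\Omega_R=\sum_\G\frac1{|\Aut\G|}\int_{\R_+^E}\rho_R\,T_\G(\nabla\Psi_R)\det\Hess\Psi_R\;d\ell+o(1),
\]
where $T_\G$ is the polynomial $T_\G(y)=\int_{\Mb_\G}\exp(\iota_\G^*[\Omega']+\sum y_e\nu_e)$.

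\smallskip
{\it Step 3: passing to the limit.} By Lemma~\ref{lem:smooth}(d) and the formula for $\iota_\G^*\delta$, the last sum tends to $\int\Ss_{g,n}(r)$. On the other hand, $\rho_R$ increases to $1$, and $(-1)^m\omega_\theta^N\geq0$ by Theorem~\ref{thm:A}. Monotone convergence concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Expand $\exp(M\delta_\G)$ in \eqref{eq:S} by applying \eqref{eq:exp} to each factor of $\Mb_\G$. A stable graph together with a stable graph at each of its vertices is the same thing as a stable graph with a distinguished set $I$ of edges. By Lemma~\ref{lem:flow}(a), $y\in\Nn_\G$ if and only if $2\pi\sqrt y$ is feasible. Hence
\begin{equation}\label{eq:Sw}
\Ss_{g,n}(r)=\sum_\G\frac1{|\Aut\G|}\,\iota_{\G*}\int_{[0,M]^E}\mathrm w_\G(\theta,2\pi\sqrt y)\exp\Big(\kappa(r)+\sum_ey_e\nu_e\Big)dy .
\end{equation}
If $y_e\geq\chi^2$, the terms $I$ and $I\setminus\{e\}$ of $\mathrm w_\G$ cancel, by Lemma~\ref{lem:flow}(b). So we may integrate over $\R_+^E$; in particular, $\Ss_{g,n}$ does not depend on $M$. Substituting $\phi_e=2\pi\sqrt{y_e}$, so that $2\pi^2dy_e=\phi_ed\phi_e$, gives the stated formula.

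The result is a finite sum of integrals of polynomials over polytopes, whose facets have fixed directions and move affinely with $\theta$. The inequality \eqref{eq:cut} is strict when $W$ contains all the vertices, and it involves $\phi$ for all other nonempty $W$. So the sum is continuous and piecewise polynomial. The sign and the vanishing follow from Theorem~\ref{thm:A}(a).
\end{proof}

\begin{example}
Let $(g,n)=(1,2)$ and $r=(0,1+a)$ with $0\leq a<1$. Graphs with a loop have weight zero. The separating edge has weight $1$ on $\phi<2\pi a$. The graph with two vertices joined by two edges has weight $-1$ on $\phi_1+\phi_2<2\pi a$. Therefore
\[
\Vol_{1,2}=\frac{\pi^4}{12}\Big[(1-r_2^2)(3-r_2^2)+(2a^2-a^4)-4a^4\Big]=-\frac{\pi^4}3\,a(1+a)(1-a)^2 .
\]
This is negative for $0<a<1$ and vanishes at $a=0$, as Theorem~\ref{thm:A} predicts.
\end{example}

\section{Comparison with flat volumes}

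Sauvaget defines classes $s_{g,n}(r)\in H^*(\Mb_{g,n})$ as rescaled limits, for $k\to\infty$, of Segre classes of spaces of $k$-differentials, and sets $V_{g,n}=(-1)^N\int s_{g,n}$. In the range of Corollary~\ref{cor:C}, he proves \cite[\S1.2 and \S2.2]{Sau} that the limits exist, are continuous and piecewise polynomial, and are determined by two conditions. The first is that $s_{g,n}=\exp(-\kappa(r)/2)$ for $r_n\leq1/2$. The second is
\begin{equation}\label{eq:rec}
\frac{\pa s_{g,n}}{\pa r_n}=r_n\psi_ns_{g,n}-\sum_\G\frac1{|\Aut\G|}\int\iota_{\G*}\Big(1\otimes\bigotimes_{v\neq v_0}s_{g_v,n_v}(r_v,b_v)\Big)\prod_eb_e\;db .
\end{equation}
Here $\G$ runs over the nontrivial stable graphs in which the $n$-th leg lies on a vertex $v_0$ of genus $0$, and every edge joins $v_0$ to another vertex. The integral is over the $b\in\R_+^E$ such that $\sum b_e=-D_{v_0}$ and each $2\pi(r_v,b_v)$ is a hyperbolic angle datum. The measure $db$ is Lebesgue measure in all but one of the $b_e$.

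\begin{proof}[Proof of Corollary~\ref{cor:C}]
Multiply the part of $\Ss_{g,n}$ of complex degree $k$ by $(-1/2)^k$. By Proposition~\ref{prop:vol}, it is enough to show that the resulting class satisfies the two conditions. If all $r_j\leq1/2$, then all $D_v\geq0$, and only the trivial graph contributes to \eqref{eq:Sw}. This is the first condition.

For the second, put $y_e=b_e^2$ with $b_e\geq0$ in \eqref{eq:S}, and differentiate at a generic $r_n$. The integrand contributes $-2r_n\psi_n\Ss_{g,n}$. The domain is cut out by the inequalities $D(W)+\sum_{\pa W}b_e\geq0$, where $D(W)=\sum_{v\in W}D_v$, and it suffices to take $W$ connected. The hyperplanes that move are those for which $W$ carries the $n$-th leg, and they are pairwise distinct. Each contributes minus the integral over its intersection with the domain, which can occur only if $D(W)<0$.

Suppose that $W$ carries $k$ legs. The sum of their $r_j$ is at most $2+(k-1)/2\leq k+1$. If the subcurve $W$ had positive arithmetic genus, we would get $D(W)\geq k+1-\sum_{j\text{ at }W} r_j\geq0$. So $W$ is a tree of rational curves. Contracting $W$ and each component of its complement gives a graph as in \eqref{eq:rec}.

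On the hyperplane of $W$, a feasible flow bounded by $b$ must enter $W$ with value exactly $b_e$ along each $e\in\pa W$, and its constraint at each vertex of $W$ must be an equality. So the sum and the integral factor. Each component of the complement contributes $\Ss_{g_v,n_v}(r_v,b_v)$.

Inside the tree $W$ the flow is uniquely determined. Its value $b_B$ at a node depends only on the corresponding boundary divisor $B$ of $\Mb_{0,n_{v_0}}$, and $|b_B|\leq\sum r_j<\chi$. By \eqref{eq:exp} with $c_B=b_B^2-M$, the sum over all trees equals
\[
\exp\Big(\kappa_1-\sum_ia_i^2\psi_i+\sum_Bb_B^2B\Big),
\]
where the $a_i$ are the numbers $r_j$ and $-b_e$ at $v_0$, so that $\sum a_i=n_{v_0}-2$. The exponent restricts to a class of the same form on every boundary stratum. On $\Mb_{0,4}$, where $\sum a_i=2$, its degree is $1-\sum a_i^2+\sum_{i=2}^4(a_1+a_i-1)^2=0$. One-dimensional strata span the second homology \cite{Kee}, so the exponent vanishes and $W$ contributes $1$.

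Each edge of $\pa W$ carries the factor $-2b_e$ and raises the degree by one. After the rescaling this factor becomes $b_e$, and we obtain \eqref{eq:rec}.
\end{proof}

\appendix
\section{Some convex analysis}

Let $\G$ be a stable graph. Recall that $\sum_vD_v>0$ and that $M\geq\chi^2$.

\begin{lemma}\label{lem:flow}
{\rm(a)} A point $y\geq0$ lies in $\Nn_\G$ if and only if $\sum_{v\in W}D_v+\sum_{e\in\pa W}\sqrt{y_e}\geq0$ for all $W$. The set $\Nn_\G$ is nonempty, closed and convex, and $\Phi_\G(\ell)=\min_{y\in\Nn_\G}y\cdot\ell$.

{\rm(b)} Every feasible flow can be replaced by one with all $|b_e|\leq\chi$, without increasing any $|b_e|$. We have $\Phi_\G|_{\ell_e=0}=\Phi_{\G/e}$. If $y_e\geq\chi^2$, then $y\in\Nn_\G$ if and only if $y|_{E\setminus\{e\}}\in\Nn_{\G/e}$.

{\rm(c)} On the open orthant, $\Phi_\G$ is locally $C^{1,1}$ and $-2M\sum d\ell_e^2/\ell_e\leq\Hess\Phi_\G\leq0$.
\end{lemma}

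\begin{proof}
The criterion in (a) is Gale's theorem \cite{Gal} on the existence of flows with given capacities and demands. The other assertions of (a) follow from it and from the definitions.

For (b), subtract circulations along directed cycles until none is left. The remaining flow is a sum of flows along simple paths, of total amount at most $\sum\max(D_v,0)\leq\chi$. Moreover, a feasible flow on $\G$ induces one on $\G/e$, and every feasible flow on $\G/e$ arises in this way. The last two assertions follow.

For (c), let $b$ be the minimizer at $\ell$, and let $b'$ be any feasible flow. By convexity of the feasible set, $\sum\ell_eb_e(b_e'-b_e)\geq0$. So, for $\ell'=\ell+\tau$,
\[
\sum\ell'_e(b'_e)^2\geq\sum\ell_e'b_e^2+\sum\big(2\tau_eb_e(b'_e-b_e)+\ell'_e(b'_e-b_e)^2\big)\geq\sum\ell_e'b_e^2-\sum\frac{\tau_e^2b_e^2}{\ell_e'} .
\]
Hence $-M\sum\tau_e^2/\ell'_e\leq\Phi_\G(\ell+\tau)-\Phi_\G(\ell)-\sum\tau_eb_e^2\leq0$, which gives the claim.
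\end{proof}

The last lemma provides the smoothing used in Proposition~\ref{prop:vol}.

\begin{lemma}\label{lem:smooth}
For large $R$ there are smooth concave functions $\Psi_R$ on $\R_{\geq0}^E$, one for each $\G$ and compatible with isomorphisms, with the following properties.
\begin{itemize}
\item[(a)] Where $\ell_e<\sqrt R-1$, the function $\Psi_R$ equals the one attached to $\G/e$.
\item[(b)] $|\Psi_R-\Psi_\G|\leq C\sqrt R$ and $\nabla\Psi_R\in[-M,0]^E$.
\item[(c)] $-C\sum d\ell_e^2/\ell_e\leq\Hess\Psi_R\leq0$.
\item[(d)] For every polynomial $T$,
\[
\lim_{R\to\infty}\int_{\R_+^E}\rho_R\,T(\nabla\Psi_R)\det\Hess\Psi_R\;d\ell=(-1)^{|E|}\int_{\Nn_\G\cap[0,M]^E}T\big((y_e-M)_e\big)\,dy .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $p_1(s)$ equal $0$ for $s\leq1$, $(s-1)^2/2$ for $1\leq s\leq2$, and $s-3/2$ for $s\geq2$. Put $p(s)=\sqrt R\,p_1(s/\sqrt R)$. Define $\Psi_R$ as the convolution of $\Psi_\G((p(\ell_e))_e)$ with a product of copies of a fixed mollifier supported in $[-1,1]$.

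By Lemma~\ref{lem:flow}(b), $\Psi_\G$ is a minimum of linear functions with slopes in $[-M,0]$, and it is compatible with contractions. The function $p$ is convex, with $0\leq p'\leq1$ and $|p(s)-s|\leq2\sqrt R$ for $s\geq0$. This gives the concavity, (a) and (b). We also have $(p')^2/p+p''\leq C/s$ for $s>\sqrt R$. So (c) follows from Lemma~\ref{lem:flow}(c), applied with $p+\e$ in place of $p$ and then letting $\e\to0$.

For (d), note that the gradient of a concave function has convex fibers, and so it is injective where the Hessian is nondegenerate. By Sard's theorem, the push-forward of $\rho_R|\det\Hess\Psi_R|\,d\ell$ by $\nabla\Psi_R$ has density at most $1$. The density equals $1$ almost everywhere on the image of $\{\rho_R=1\}$, and $0$ off the image of $\nabla\Psi_R$.

Let $y\in(0,M)^E$. The points where $\nabla\Psi_R=(y_e-M)_e$ are the critical points of the concave function
\[
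\Psi_R(\ell)+\sum_e(M-y_e)\ell_e=\Phi_\G(\ell)-y\cdot\ell+O(\sqrt R).
\]
If $y\notin\Nn_\G$, a separating hyperplane shows that this function is unbounded above, so it has no critical point. If $y$ is interior to $\Nn_\G$, then $\Phi_\G(\ell)-y\cdot\ell\leq-\e|\ell|$ for some $\e>0$. The maximum is then attained at a point with $|\ell|=O(\sqrt R/\e)$, where $\rho_R=1$ for large $R$. This point is interior to the orthant, because the derivative in $\ell_e$ is $M-y_e>0$ near $\ell_e=0$. As $\pa\Nn_\G$ has measure zero, dominated convergence proves (d).
\end{proof}

\end{document}
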